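# The lifespan of classical solutions of general 3-D quasilinear wave equations with small initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 3-D equation $\sum_{i,j=0}^3g^{ij}(u,\partial u)\partial_{ij}u=0$ with data $\varepsilon(u_0,u_1)$, where $u_0,u_1\in C_0^\infty(\mathbb R^3)$ and the terms of type $\partial u\,\partial^2u$ violate the null condition. We prove that every nontrivial pair $(u_0,u_1)$ leads to blowup for small $\varepsilon$. No symmetry, compression or nondegeneracy condition is assumed. For the lifespan $T_\varepsilon$, we determine $\varepsilon\ln T_\varepsilon$ up to an error $O(\varepsilon^J)$ for every $J$. In particular, $T_\varepsilon=(1+o(1))\exp(\tau_0/\varepsilon+\tau_1)$, where $\tau_0$ and $\tau_1$ are computed from two linear wave equations. The second derivatives of $u$ blow up at the rate $(T_\varepsilon-t)^{-1}$, while $u$ and $\partial u$ stay small.

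## §1. Introduction and main results

Let $u$ solve the Cauchy problem

$$
\begin{cases}\displaystyle\sum_{i,j=0}^3g^{ij}(u,\partial u)\partial_{ij}u=0,\qquad t\ge0,\ x\in\mathbb R^3,\\ (u,\partial_tu)(0,x)=(\varepsilon u_0(x),\varepsilon u_1(x)).\end{cases}\tag{1.1}
$$

Here $x_0=t$, $\partial=(\partial_0,\dots,\partial_3)$, and $u_0,u_1$ are smooth and supported in $\{|x|\le M\}$. The coefficients $g^{ij}=g^{ji}$ are smooth near the origin, with

$$
g^{ij}(u,\partial u)=m^{ij}+d^{ij}u+\sum_ke^{ijk}\partial_ku+O(|u|^2+|\partial u|^2),\qquad m=\operatorname{diag}(1,-1,-1,-1).
$$

We write $T_\varepsilon$ for the lifespan of the $C^\infty$ solution. For $\omega\in\mathbb S^2$, put $\hat\omega=(-1,\omega)$ and

$$
\kappa_1(\omega)=\sum d^{ij}\hat\omega_i\hat\omega_j,\qquad \kappa_2(\omega)=\sum e^{ijk}\hat\omega_i\hat\omega_j\hat\omega_k .
$$

If $\kappa_2\equiv0$, small solutions are known to be global. This is due to Christodoulou [6] and Klainerman [16] for $g=g(\partial u)$, to Alinhac [5] and Lindblad [19] for $g=g(u)$, and to Ding, Liu and Yin [9] in the mixed case.

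If $\kappa_2\not\equiv0$ and $g=g(\partial u)$, John [15] and Hörmander [13] proved $\liminf\varepsilon\ln T_\varepsilon\ge\tau_0$ with an explicit $\tau_0$. The bound was shown to be sharp by John [14] in a radial case, and by Alinhac [2–4] under a nondegeneracy condition on the data. Under such a condition, [2] also gives a full expansion of the lifespan in two dimensions. Christodoulou [7], Christodoulou and Miao [8], and Speck [21] developed a theory of shock formation that needs no nondegeneracy. An argument for the blowup of all rescaled compactly supported data is outlined in [21]; see also [12]. Recently, Klainerman, Wang, Yang and Yu [17] used [8] to prove $\lim\varepsilon\ln T_\varepsilon=\tau_0$ for the irrotational Euler equations with arbitrary compactly supported data.

If $\kappa_2\not\equiv0$ and $g$ also depends on $u$, less is known. Ding, Witt and Yin [10] found $\lim\varepsilon\ln T_\varepsilon$ for radial solutions of $\partial_t^2u-(1+u+\partial_tu)\Delta u=0$. An extension to (1.1) is asserted without proof in [10, Remark 1.3]. The two-dimensional analogue is proved in [11] under a nondegeneracy condition.

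This leaves two questions. Does (1.1) blow up at the predicted time for all data? And what is the asymptotic size of $T_\varepsilon$ itself, which the limit of $\varepsilon\ln T_\varepsilon$ fixes only up to a factor $e^{o(1/\varepsilon)}$? We answer both.

Let $\sum_{j\ge0}\varepsilon^{j+1}w_j$ be the formal power series solution of (1.1). Thus $w_0$ is the free wave with data $(u_0,u_1)$. Each $w_j$ with $j\ge1$ solves a linear wave equation with zero data. For example, with $\Box=\partial_t^2-\Delta$,

$$
\Box w_1=-\sum_{i,j}\Big(d^{ij}w_0+\sum_ke^{ijk}\partial_kw_0\Big)\partial_{ij}w_0 .
$$

Lemma 2.3 below shows that

$$
t\,w_j(t,(t+s)\omega)=\Pi_j(\ln t,s,\omega)+o(1)\qquad(t\to\infty),
$$

where $\Pi_j$ is a polynomial in its first argument, with smooth coefficients. Set $F_j(s,\omega)=\Pi_j(0,s,\omega)$. Then $F_0$ is the Friedlander radiation field of the data. It is supported in $|s|\le M$, and it vanishes identically only if the data do [13, Theorems 6.2.1, 6.2.2].

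For a function $F(s,\omega)$, let $a_F=\frac12\kappa_1\partial_sF$ and $b_F=\frac12\kappa_2\partial_s^2F$. Define

$$
\tau_F(s,\omega)=\begin{cases}\displaystyle\int_0^1\frac{d\lambda}{a_F\lambda+b_F}&\text{if } b_F>0,\ a_F+b_F>0,\\ +\infty&\text{otherwise,}\end{cases}\qquad \mathcal T(F)=\min_{|s|\le M,\ \omega\in\mathbb S^2}\tau_F .
$$

Finally, put

$$
\tau_0=\mathcal T(F_0),\qquad \Gamma=\{\tau_{F_0}=\tau_0\},\qquad \tau_1=-\max_\Gamma\int_0^1\frac{a_{F_1}\lambda+b_{F_1}}{(a_{F_0}\lambda+b_{F_0})^2}\,d\lambda .\tag{1.2}
$$

**Theorem 1.1.** *Suppose that $\kappa_2\not\equiv0$ and $(u_0,u_1)\not\equiv0$. Then $0<\tau_0<\infty$, and $T_\varepsilon<\infty$ for all small $\varepsilon>0$. For every integer $J\ge1$,*

$$
\varepsilon\ln T_\varepsilon=\mathcal T\big(F_0+\varepsilon F_1+\dots+\varepsilon^{J-1}F_{J-1}\big)+O(\varepsilon^J)\qquad(\varepsilon\to0^+).\tag{1.3}
$$

*In particular,*

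$$
\lim_{\varepsilon\to0^+}e^{-\tau_0/\varepsilon}\,T_\varepsilon=e^{\tau_1}.\tag{1.4}
$$

*Moreover, with $C$ independent of $\varepsilon$, one has $|u|+(1+t)|\partial u|\le C\varepsilon$ for $t<T_\varepsilon$, and*

$$
\frac1{C(T_\varepsilon-t)}\le\|\partial^2u(t,\cdot)\|_{L^\infty}\le\frac C{T_\varepsilon-t},\qquad \frac{T_\varepsilon}2\le t<T_\varepsilon .\tag{1.5}
$$

**Remark 1.1.** For the equation of [10], $\kappa_1=-1$ and $\kappa_2=1$. Where it is finite, $\tau_{F_0}$ equals $\frac2{F_0'}\ln\frac{F_0''}{F_0''-F_0'}$, or $2/F_0''$ if $F_0'=0$. So the case $J=1$ of (1.3) contains the main theorem of [10] and removes its symmetry assumption.

**Remark 1.2.** After normalizing the sound speed, the potential equation of [17] has the form (1.1). In [17] a shock is obtained at a time $T^e_\varepsilon\ge T_\varepsilon$ with the same leading asymptotics. Our proof shows that the outgoing characteristic foliation collapses at $T_\varepsilon$ itself. To our knowledge, (1.3) for $J\ge2$ and (1.4) are new for general data even when $g=g(\partial u)$. As in [10] and [17], the required smallness of $\varepsilon$ depends on $(u_0,u_1)$.

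**Remark 1.3.** Suppose that $\Gamma$ is a single point, at which the Hessian of $\tau_{F_0}$ is positive definite. Then (1.3) and the implicit function theorem give an asymptotic series $T_\varepsilon\sim e^{\tau_0/\varepsilon+\tau_1}(1+c_1\varepsilon+c_2\varepsilon^2+\cdots)$. A degenerate minimum need not have an expansion in integer powers, as $\min_s(s^4+\varepsilon s)$ shows. For this reason the minimum in (1.3) is left unevaluated.

The proof has three parts. In §2 we follow $u$ up to the time $\varepsilon^{-2J}$ and match it with a solution of Hörmander's asymptotic equation. In §3 we show that, near the light cone and in characteristic coordinates, this approximation holds until the coordinates degenerate. In §§4–5 we exclude an earlier singularity inside the cone and deduce the two bounds on $T_\varepsilon$.

Several tools come from earlier work. The characteristic coordinates (the "blowup system"), the good unknown, and the use of an increasing weight in the retarded variable are Alinhac's [1–4]. Following Alinhac and Christodoulou [7], we let the high-order energies blow up at a rate independent of the order, and then recover bounds at lower order. For the Euler system, Shkoller and Vicol [20] obtained estimates without loss of derivatives in related coordinates. Here we write (1.1) as a symmetric system for $\partial u$. Two algebraic identities, (3.8), then allow a coercive term to absorb the commutators whose coefficients grow with the order. The proof uses neither a Nash–Moser scheme nor any earlier shock formation theorem.

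We use the following notation. Repeated indices $i,j,k$ are summed from $0$ to $3$, and $l$ from $1$ to $3$. We set $r=|x|$, $\omega=x/r$, $q=r-t$ and $\langle q\rangle=1+|q|$. The letter $\Omega$ denotes a rotation field $x_l\partial_{l'}-x_{l'}\partial_l$, and $Z$ denotes any of

$$
\partial_i,\qquad \Omega,\qquad t\partial_t+r\partial_r,\qquad t\partial_l+x_l\partial_t .
$$

Dividing (1.1) by $g^{00}$ changes none of $u,w_j,\kappa_1,\kappa_2$, so we assume $g^{00}=1$. We fix an integer $J\ge2$ and put

$$
t_\varepsilon=\varepsilon^{-2J}.
$$

The parameter $\varepsilon$ is always small, depending on $J$ and on the number of derivatives considered.

We also use the standard local theory [13, §6.4]. The solution vanishes for $r\ge t+M$. It extends beyond a finite time $T$ if $(u,\partial u)$ stays small and $\partial^2u$ stays bounded on $[0,T)\times\mathbb R^3$.

## §2. The approximate solution

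In this section we construct the approximate solution and compare it with $u$ at $t=t_\varepsilon$. We begin with the functional $\mathcal T$.

**Lemma 2.1.** *One has $0<\tau_0<\infty$. The functional $\mathcal T$ is Lipschitz in a $C^2$ neighborhood of $F_0$, and $\mathcal T(F_0+\varepsilon F_1)=\tau_0+\varepsilon\tau_1+o(\varepsilon)$.*

*Proof.* The zero set of the analytic function $\kappa_2$ is nowhere dense. Choose $\omega$ with $\kappa_2(\omega)\ne0$ and $F_0(\cdot,\omega)\not\equiv0$. The function $f=\frac12\kappa_2\partial_sF_0(\cdot,\omega)$ is nontrivial, has compact support and has mean zero. Hence there is a point where $f>0$ and $f'>0$, and a point where $f<0$ and $f'>0$. Since $b_{F_0}=f'$ and $a_{F_0}=(\kappa_1/\kappa_2)f$, at one of these points $b_{F_0}>0$ and $a_{F_0}\ge0$. Thus $\tau_0<\infty$.

By Fatou's lemma, $1/\tau_F$ is a continuous function of $(a_F,b_F)\in\mathbb R^2$. So the minimum defining $\mathcal T$ is attained and positive. For $F$ near $F_0$, it is attained in the compact set $\{\tau_{F_0}\le\tau_0+1\}$, where $\tau_F$ depends smoothly on $(a_F,b_F)$. This gives the Lipschitz property.

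On the same set, $\tau_{F_0+\varepsilon F_1}=\tau_{F_0}-\varepsilon I+O(\varepsilon^2)$, where $I$ is the integral in (1.2). Evaluating on $\Gamma$ gives the upper bound in the expansion. The lower bound holds because the minimum points accumulate only on $\Gamma$ as $\varepsilon\to0$. ∎

For smooth $f$ supported in $r\le t+M$, write

$$
|f|_n=\sum_{|\alpha|\le n}|\partial Z^\alpha f|,\qquad [f]_n=|f|_n+\langle q\rangle^{-1}\sum_{|\alpha|\le n}|Z^\alpha f|,\qquad \|f\|_n=\big\||f|_n\big\|_{L^2(\mathbb R^3)} .
$$

We recall the Klainerman–Sobolev inequality [13, §6.5] and Lindblad's Hardy inequality [18]:

$$
(1+t)\langle q\rangle^{1/2}|f|\le C\sum_{|\alpha|\le2}\|Z^\alpha f\|_{L^2},\qquad \|\langle q\rangle^{-1}f\|_{L^2}\le C\|\partial_rf\|_{L^2}.\tag{2.1}
$$

Together with an integration in $r$, they give

$$
[f]_n\le C(1+t)^{-1}\langle q\rangle^{-1/2}\|f\|_{n+2},\qquad \big\|[f]_n\big\|_{L^2}\le C\|f\|_n .\tag{2.2}
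$$

Let $n$ be even and $|\alpha|\le n$. Commuting $Z^\alpha$ with (1.1) expresses $g^{ij}\partial_{ij}Z^\alpha u$ as a linear combination of terms $Z^\beta(g-m)\,\partial^2Z^\gamma u$, with $|\beta|+|\gamma|\le n$ and $|\gamma|<n$. Since $\langle q\rangle|\partial f|\le C\sum|Zf|$, we obtain

$$
|g^{ij}\partial_{ij}Z^\alpha u|\le C\big([u]_{n/2}|u|_n+[u]_n|u|_{n/2}\big)\tag{2.3}
$$

wherever $\langle q\rangle[u]_{n/2}$ is small.

**Lemma 2.2.** *Let $\ell=\ln(2+t)$. For all $j,n\ge0$, one has $\|w_j\|_n\le C\ell^j$ for $t\ge0$. For small $\varepsilon$, one has $T_\varepsilon>2t_\varepsilon$, and $R_j=u-\sum_{p<j}\varepsilon^{p+1}w_p$ satisfies*

$$
\|R_j\|_n\le C\varepsilon^{j+1}\ell^j,\qquad 0\le t\le2t_\varepsilon .\tag{2.4}
$$

*Proof.* Let $n\ge4$ be even. As long as $\|u\|_n\le\varepsilon^{1/2}$, the energy inequality and (2.2)–(2.3) give $\|u\|_n\le C\varepsilon\exp(C\varepsilon^{1/2}\ell)$. Since $\varepsilon^{1/2}\ln t_\varepsilon\to0$, a continuity argument proves $T_\varepsilon>2t_\varepsilon$ and (2.4) for $j=0$.

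Write (1.1) as $\Box u=\mathcal N(u)$. By (2.2), the $p$-linear term $\mathcal N_p$ of the Taylor expansion of $\mathcal N$ satisfies, for $p\ge2$,

$$
\sum_{|\alpha|\le n}\|Z^\alpha\mathcal N_p(f_1,\dots,f_p)\|_{L^2}\le C(1+t)^{-1}\|f_1\|_{n+2}\cdots\|f_p\|_{n+2}.
$$

In the same norm, the Taylor remainder of order $p$ at $u$ is $O(\varepsilon^p(1+t)^{-1})$.

We now use induction on $j$, for all $n$ at once. For $j\ge1$, $\Box w_j$ is a sum of terms $\mathcal N_p(w_{j_1},\dots,w_{j_p})$ with $j_1+\dots+j_p=j+1-p\le j-1$. It is therefore $O(\ell^{j-1}(1+t)^{-1})$ in this norm.

Next, insert $u=\sum_{p<j-1}\varepsilon^{p+1}w_p+R_{j-1}$ into $\mathcal N(u)$. In $\Box R_j$, the terms without $R_{j-1}$ of degree at most $j$ in $\varepsilon$ cancel. As $\varepsilon\ell\le1$, the rest is $O(\varepsilon^{j+1}\ell^{j-1}(1+t)^{-1})$. At $t=0$, the equation gives $\|R_j\|_n=O(\varepsilon^{j+1})$. The energy inequality for $\Box$ completes the induction. ∎

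Consider the coordinates $(t,q,\omega)$, with $q$ bounded and $t$ large. In these coordinates, the fields $Z$ and the fields $t\partial_t,\partial_q,\Omega$ are linear combinations of each other, with coefficients smooth in $(1/t,q,\omega)$. We write $O^*$ for a function which is $O(t^{-1}\ln^Ct)$, locally uniformly in $q$, together with each of its derivatives by these fields.

**Lemma 2.3.** *There are polynomials $\Pi_j(\theta,q,\omega)$ in $\theta$, with smooth coefficients vanishing for $q\ge M$, such that $tw_j=\Pi_j(\ln t,q,\omega)+O^*$ and*

$$
2\partial_\theta\partial_q\Pi_j=\sum_{p+p'=j-1}(\kappa_1\Pi_p+\kappa_2\partial_q\Pi_p)\,\partial_q^2\Pi_{p'} .\tag{2.5}
$$

*Proof.* By Lemma 2.2 and (2.2), $\tilde w_j=tw_j$ and its derivatives are $O(\ell^j)$. In the coordinates $(t,q,\omega)$,

$$
r\Box f=(\partial_t^2-2\partial_t\partial_q-r^{-2}\Delta_\omega)(rf).
$$

The Cartesian derivative $\partial_i$ equals $\hat\omega_i\partial_q$ plus $t^{-1}$ times a combination of $t\partial_t$ and $\Omega$. Multiplying the equation for $w_j$ by $t^2$ therefore gives

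$$
2\,t\partial_t\partial_q\tilde w_j=\sum_{p+p'=j-1}(\kappa_1\tilde w_p+\kappa_2\partial_q\tilde w_p)\,\partial_q^2\tilde w_{p'}+O^* .
$$

By induction, the right side is a polynomial in $\ln t$ plus $O^*$. Integrate in $q$ from $q=M$ and then in $\ln t$, using $\int_t^\infty O^*\,dt/t=O^*$. ∎

From now on let

$$
F=\sum_{j=0}^J\varepsilon^jF_j,\qquad a=a_F,\qquad b=b_F,\qquad \tau^*=\mathcal T(F),\qquad \Sigma=[-M-1,M]\times\mathbb S^2 .
$$

By Lemma 2.1, $\tau^*=\tau_0+O(\varepsilon)$. Define functions of $(\tau,s,\omega)$ by

$$
\bar\mu=1-(a+b)\int_0^\tau e^{-a\tau'}d\tau',\quad \bar P=\partial_sF,\quad \bar\phi=M-\int_s^M\bar\mu\,ds',\quad \bar U=-\int_s^M\bar P\bar\mu\,ds' .
$$

Each of their derivatives is bounded on $[0,\tau_0+1]\times\Sigma$, uniformly in $\varepsilon$. They satisfy

$$
\partial_\tau\bar\mu=-(a\bar\mu+b),\qquad 2\partial_\tau\bar\phi=-(\kappa_1\bar U+\kappa_2\bar P).\tag{2.6}
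$$

**Lemma 2.4.** *There is $c>0$ such that the following statements hold on $[0,\tau_0+1]\times\Sigma$.*

(i) *$\partial_\tau\bar\mu\le-c$ wherever $\bar\mu\le2/3$.*

(ii) *$\min_\Sigma\bar\mu\ge c(\tau^*-\tau)$ for $\tau\le\tau^*$, and $\min_\Sigma\bar\mu\le-c(\tau-\tau^*)$ for $\tau\ge\tau^*$.*

(iii) *At $t=t_\varepsilon$, $\tau=\varepsilon\ln t_\varepsilon$ and $x=(t+\bar\phi)\omega$, the differences $tu/\varepsilon-\bar U$ and $t\partial_ru/\varepsilon-\bar P$ are $O(\varepsilon^J)$, together with each derivative in $(s,\omega)$.*

*Proof.* If $\bar\mu\le2/3$, the formula for $\bar\mu$ bounds $a+b$ below by a positive constant. Since $\partial_\tau\bar\mu=-(a+b)e^{-a\tau}$, this gives (i).

By (2.6), $\bar\mu(\cdot,s,\omega)$ reaches zero exactly at $\tau=\tau_F(s,\omega)$. For $s\le-M$ we have $\bar\mu=1+O(\varepsilon)$. Hence the first zero on $\Sigma$ occurs at $\tau^*$, and (ii) follows from (i).

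For $(\varepsilon,\tau)$ near $(0,0)$, define $V$ by $V(\tau,\bar\phi,\omega)=\bar U$. It is smooth in $(\varepsilon,\tau,q,\omega)$ for $-M-2\le q\le M$, and $\partial_qV=\bar P$ at $q=\bar\phi$. By (2.6),

$$
2\partial_\tau\partial_qV=(\kappa_1V+\kappa_2\partial_qV)\partial_q^2V,\qquad V|_{\tau=0}=F,\qquad V|_{q=M}=0 .
$$

Take the Taylor polynomial of $V$ of degree $J$ in $(\varepsilon,\tau)$, and put $\tau=\varepsilon\theta$. The coefficients of the powers $\varepsilon^j$ satisfy (2.5), equal $F_j$ at $\theta=0$, and vanish at $q=M$. They are therefore the $\Pi_j$. By Lemmas 2.2 and 2.3, at $t=t_\varepsilon$ we get

$$
tu/\varepsilon-V(\varepsilon\ln t,q,\omega)=O\big((\varepsilon\ln t)^{J+1}+t^{-1}\ln^Ct\big)=O(\varepsilon^J),
$$

and likewise for each derivative in $(q,\omega)$. This proves (iii). ∎

## §3. Estimates for the blowup system

In this section we follow $u$ near the light cone for $t\ge t_\varepsilon$.

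Let $h=(-g^{ll'})_{1\le l,l'\le3}$, which is close to the identity. Define symmetric matrices $A^i(u,\partial u)$ by

$$
A(\xi)=A^i\xi_i=\begin{pmatrix}\xi_0+2g^{0l}\xi_l&-(h\xi')^T\\-h\xi'&\xi_0h\end{pmatrix},\qquad \xi=(\xi_0,\xi') .
$$

Their values at the origin are denoted by $A_*^i$. With $g(\xi,\xi)=g^{ij}\xi_i\xi_j$, we have

$$
A^i\partial_i(\partial f)=(g^{ij}\partial_{ij}f,0,0,0),\qquad A(\xi)\xi=(g(\xi,\xi),0,0,0).\tag{3.1}
$$

Introduce coordinates $(t,s,\omega)$, with $(s,\omega)\in\Sigma$, by

$$
r=t+\phi(t,s,\omega),\qquad \mu=\partial_s\phi>0 .
$$

From now on, $D_0=t\,\partial/\partial t$, $\partial_s$, $\Omega$ and the spherical gradient $\nabla=(\nabla_1,\nabla_2,\nabla_3)$ are taken in these coordinates. The symbols $\partial_i$ and $Z$ keep their Cartesian meaning. Put

$$
\bar\partial=(t^{-1}D_0,\,r^{-1}\nabla),\qquad \eta=-t\bar\partial\phi,\qquad \xi=\hat\omega+t^{-1}\eta .
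$$

Then

$$
\xi=\mu\,\partial s,\qquad \partial_i=\bar\partial_i+\mu^{-1}\xi_i\partial_s,\qquad \partial_r=\mu^{-1}\partial_s .\tag{3.2}
$$

We determine $\phi$ from the eikonal equation

$$
g(\xi,\xi)=0,\qquad \phi(t_\varepsilon,s,\omega)=\bar\phi(\varepsilon\ln t_\varepsilon,s,\omega),\tag{3.3}
$$

choosing the root $\xi_0$ near $-1$. For each $s$ this is a Hamilton–Jacobi equation on $\mathbb S^2$, so a smooth solution exists for $t$ near $t_\varepsilon$. Set

$$
U=\frac t\varepsilon u,\qquad v=\frac t\varepsilon\partial u,\qquad P=\frac t\varepsilon\partial_ru=(0,\omega)\cdot v,\qquad z=(U,P,\phi),
$$

and let $\bar z=(\bar U,\bar P,\bar\phi)$, evaluated at $\tau=\varepsilon\ln t$. At $s=M$ we have $\phi=M$, and $U,v$ vanish to infinite order. By (3.2),

$$
U_s=P\mu,\qquad v=P\hat\omega+t^{-1}\big(P\eta+t\bar\partial U-(U,0,0,0)\big).\tag{3.4}
$$

By (3.1), $\mathcal Lv=0$, where $\mathcal L=A^i\partial_i-t^{-1}A^0$. In the new coordinates,

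$$
\mu\mathcal L=A(\xi)\partial_s+t^{-1}\mu\mathcal M,\qquad \mathcal M=A^0(D_0-1)+\frac trA^l\nabla_l .
$$

Write $g=m+\varepsilon t^{-1}\tilde g$ and $A=A_*+\varepsilon t^{-1}\tilde A$, where $\tilde g$ and $\tilde A$ are smooth functions of $(\varepsilon/t,U,v)$. Put

$$
y=\mathcal Mv,\qquad H=t\big(A(\xi)-A_*(\hat\omega)\big)=A(\eta)+\varepsilon\tilde A(\hat\omega).
$$

The equation $\mathcal Lv=0$ becomes

$$
A(\xi)v_s+t^{-1}\mu y=A_*(\hat\omega)v_s+t^{-1}(Hv_s+\mu y)=0 .\tag{3.5}
$$

Below, a "smooth function" of given arguments may also depend smoothly on $(\varepsilon,1/t,\omega)$, up to $\varepsilon=1/t=0$. For example, $\mathcal M$ differs from $\mathcal M_*=D_0-1+A_*^l\nabla_l$ by $t^{-1}$ times a first-order operator in $D_0,\Omega$ whose coefficients are smooth functions of $(U,v,\phi)$.

Let $D$ denote any of $D_0,\partial_s,\Omega$, and let $D^\alpha$ range over all products of $|\alpha|$ such fields. The rotations act on vectors and matrices as Lie derivatives, that is, by

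$$
v\mapsto\Omega v+S_\Omega v,\qquad H\mapsto\Omega H+[S_\Omega,H],
$$

where $S_\Omega$ is the constant antisymmetric matrix with $\Omega\hat\omega+S_\Omega\hat\omega=0$. The Leibniz rule holds for all products, and $D\hat\omega=0$. By rotation invariance, $D$ commutes with $\mathcal M_*$, with $f\mapsto(0,\nabla f)$ and with $\eta\mapsto A_*(\eta)$. It also commutes with the Euclidean orthogonal projection $v\mapsto v^\perp$ onto $\hat\omega^\perp$.

**Lemma 3.1.** *There are a smooth function $f$ of $(U,v,\phi,D_0\phi,\Omega\phi)$ and smooth functions $f_1,f_2$ of $(D^\beta z)_{|\beta|\le2}$ such that*

$$
2D_0\phi+\varepsilon\tilde g(\hat\omega,\hat\omega)=t^{-1}f,\tag{3.6}
$$

$$
D_0P=t^{-1}f_1,\qquad D_0\mu=-\frac\varepsilon2(\kappa_1P\mu+\kappa_2P_s)+t^{-1}f_2 .\tag{3.7}
$$

*Furthermore,*

$$
\hat\omega\cdot H\hat\omega=t^{-1}\eta\cdot A(\xi)\eta,\qquad \hat\omega\cdot y=-t^{-1}\eta\cdot y .\tag{3.8}
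$$

*Proof.* The matrix $A(\xi)$ is symmetric, $A(\xi)\xi=0$ and $A_*(\hat\omega)\hat\omega=0$. Substituting $\hat\omega=\xi-t^{-1}\eta$ gives the first identity in (3.8). The scalar product of (3.5) with $\xi$ gives $\xi\cdot y=0$, which is the second.

Since $m(\hat\omega,\eta)=D_0\phi$, expanding $t\,g(\xi,\xi)=0$ gives (3.6) with $f=-g(\eta,\eta)-2\varepsilon\tilde g(\hat\omega,\eta)$. By (3.4), $\tilde g(\hat\omega,\hat\omega)-\kappa_1U-\kappa_2P$ is $t^{-1}$ times a smooth function of $(z,Dz)$. Differentiating (3.6) in $s$ now gives the equation for $\mu$.

Finally, $A_*^l\nabla_l(P\hat\omega)=(-2P,\nabla P)$, so $\hat\omega\cdot\mathcal M_*(P\hat\omega)=2D_0P$. Inserting (3.4) into the second identity of (3.8) gives the equation for $P$. ∎

The right sides of (3.7) lose derivatives, but they contain no negative power of $\mu$. A crude bound on higher derivatives therefore suffices to compare $z$ with $\bar z$.

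**Lemma 3.2.** *Let $K\ge10$, $\delta=1/(2K+2)$, $T\ge t_\varepsilon$ and $\varepsilon\ln T\le\tau_0+1$. Suppose that, on $[t_\varepsilon,T]\times\Sigma$, one has $|D^\alpha z|\le C$ for $|\alpha|\le2$ and $|D^\alpha z|\le Ct^\delta$ for $|\alpha|\le K+3$. Then*

$$
|D^\alpha(z-\bar z)|\le C'\varepsilon^J,\qquad |\alpha|\le K .\tag{3.9}
$$

*Proof.* The terms $t^{-1}f_1$, $t^{-1}f_2$ and their derivatives of order at most $K+1$ are $O(t^{-1/2})$. Also $t^{-1/2}\le\varepsilon^J$ and $\int_{t_\varepsilon}^\infty t^{-3/2}dt=2\varepsilon^J$. By (3.7) and Lemma 2.4(iii), $P-\bar P=O(\varepsilon^J)$ with $K+1$ derivatives. Subtracting (2.6) from (3.7), we find

$$
D_0(\mu-\bar\mu)+\frac\varepsilon2\kappa_1P\,(\mu-\bar\mu)=O(\varepsilon^{J+1}+t^{-1/2})
$$

with $K$ derivatives. Moreover, $\mu=\bar\mu$ at $t_\varepsilon$. Since $\varepsilon\ln T$ is bounded, Gronwall's inequality shows that $\mu-\bar\mu=O(\varepsilon^J)$ with $K$ derivatives in $(s,\omega)$. Derivatives containing $D_0$ are read off from the equation. The formulas $\phi=M-\int_s^M\mu\,ds'$ and $U=-\int_s^MP\mu\,ds'$ finish the proof. ∎

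At $t=t_\varepsilon$, each $D^\alpha z$ is bounded uniformly in $\varepsilon$. Indeed, Lemmas 2.2 and 2.3 bound all derivatives of $tu/\varepsilon$ in $(\ln t,q,\omega)$. The time derivatives of $\phi$ are then found by solving (3.6) for $D_0\phi$ and differentiating. So Lemma 3.2 applies with $T=t_\varepsilon$. As $J\ge2$, the following induction hypothesis holds for $T$ slightly larger than $t_\varepsilon$:

$$
\begin{gathered}T<T_\varepsilon,\qquad \varepsilon\ln T\le\tau_0+1,\qquad \phi\in C^\infty([t_\varepsilon,T]\times\Sigma),\\ \mu>0\quad\text{and}\quad|D^\alpha(z-\bar z)|\le\varepsilon\quad(|\alpha|\le K)\quad\text{on }[t_\varepsilon,T]\times\Sigma .\end{gathered}\tag{3.10}
$$

We assume (3.10) for the rest of this section. The integer $K\ge10$ is chosen in Proposition 3.6. All constants are independent of $T$ and $\varepsilon$. **The constants $C_0,c_0$ are also independent of $K$**, whereas $C$ may depend on $K$. For $\varepsilon$ small depending on $K$, we have $Ct^{-1}\le\varepsilon^2$.

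By (3.4) and (3.10),

$$
|D^\beta(U,v,\phi)|\le C,\qquad |D^\beta v^\perp|\le Ct^{-1},\qquad |\beta|\le K-1,\tag{3.11}
$$

and $C$ can be replaced by $C_0$ when $|\beta|\le2$. In particular,

$$
|u|+|\partial u|\le\frac{C_0\varepsilon}t,\qquad |\partial v|\le\frac{C_0}\mu,\qquad |\partial^2u|+|\partial A^i|\le\frac{C_0\varepsilon}{t\mu}.\tag{3.12}
$$

Put $\mu_*(t)=\min_\Sigma\mu(t,\cdot)$ and $\rho(t)=\varepsilon\ln(T/t)$.

**Lemma 3.3.** *One has $|D_0\mu|\le C_0\varepsilon$ and $\mu_*\ge c_0\rho$. Moreover, $\mu_*\ge c_0$ when $\varepsilon\ln t\le\tau_0/2$.*

*Proof.* By (3.7), (2.6) and (3.10), $D_0\mu=\varepsilon(\partial_\tau\bar\mu+O(\varepsilon))$. This gives the first bound. By Lemma 2.4(i), it also gives $D_0\mu\le-c_0\varepsilon$ wherever $\mu\le1/2$.

If $\mu(t,s,\omega)\le1/2$, then $\mu$ keeps decreasing at this rate up to time $T$, where it is still positive. Hence $\mu(t,s,\omega)\ge c_0\rho(t)$. If $\mu>1/2$, the same bound follows from $\rho\le\tau_0+1$. The last assertion follows from Lemma 2.4(ii). ∎

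Let $N=2K-4$. For $1\le|\alpha|\le N$, introduce the good unknowns

$$
\psi_\alpha=\mu^{-1}D^\alpha\phi,\qquad \dot v_\alpha=D^\alpha v-\psi_\alpha v_s .
$$

For $0\le n\le N$, define the nonnegative functions $W_n,G_n,X_n$ by

$$
W_n^2=1+\sum_{1\le|\alpha|\le n}\big(|\dot v_\alpha|^2+\psi_\alpha^2\big),\qquad G_n^2=\sum_{1\le|\alpha|\le n}|\dot v_\alpha^\perp|^2,\qquad X_n=W_n+\sum_{|\alpha|\le n}|D^\alpha U| .
$$

By (3.11), for $|\beta|\le n$,

$$
|D^\beta(U,v,\phi)|\le CX_n,\qquad |D^\beta v^\perp|\le G_n+Ct^{-1}X_n .\tag{3.13}
$$

**Lemma 3.4.** *There is a field $L=t^{-1}D_0+t^{-2}\sum_\Omega\lambda_\Omega\Omega$, with $\lambda_\Omega$ and $D\lambda_\Omega$ bounded, such that for $1\le|\alpha|\le n\le N$,*

$$
\big|\mu\mathcal L\dot v_\alpha+t^{-1}Q_\alpha\big|+|LD^\alpha\phi|\le\frac\varepsilon t\Big(C_0|\dot v_\alpha|+C_0|\psi_\alpha|+C|D^\alpha U|+CX_{n-1}\Big)+\frac C{t^2}X_n .\tag{3.14}
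$$

*Here $Q_\alpha$ is a vector satisfying*

$$
|Q_\alpha|\le CX_n,\qquad |\hat\omega\cdot Q_\alpha|\le C(G_n+t^{-1}X_n).\tag{3.15}
$$

*Proof.* Call a term *admissible* if it is bounded by the right side of (3.14), and put $\Phi=D^\alpha\phi$.

We use one observation repeatedly. Apply at most $N$ derivatives to a smooth function of $(U,v,\phi)$ and their first derivatives. In each resulting product, all factors but one have order at most $N/2+1=K-1$, so they are bounded by (3.11).

Apply $D^\alpha$ to the second form of (3.5). Since $D$ commutes with $A_*(\hat\omega)\partial_s$,

$$
A(\xi)\partial_sD^\alpha v+t^{-1}\big(\mu D^\alpha y+(D^\alpha H)v_s+\Phi_sy+Q_\alpha\big)=0 .\tag{3.16}
$$

Here $Q_\alpha$ is a linear combination, with constant coefficients, of the terms

$$
D^\beta H\,D^\gamma v_s,\qquad D^\beta\mu\,D^\gamma y,\qquad |\beta|+|\gamma|\le n,\quad |\beta|,|\gamma|\le n-1 .
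$$

These include the terms in which $D_0$ falls on $t^{-1}$.

(A) *The term $Q_\alpha$.* The first bound in (3.15) follows from the observation. For the second, write $v=p\hat\omega+v^\perp$. Then

$$
\hat\omega\cdot D^\beta H\,D^\gamma v_s=D^\beta(\hat\omega\cdot H\hat\omega)\,D^\gamma p_s+\hat\omega\cdot D^\beta H\,D^\gamma v_s^\perp,\qquad \hat\omega\cdot D^\gamma y=D^\gamma(\hat\omega\cdot y).
$$

By (3.8), the contributions of $\hat\omega\cdot H\hat\omega$ and $\hat\omega\cdot y$ are $O(t^{-1}X_n)$. It remains to bound $D^\beta H\,D^\gamma v_s^\perp$. If $|\beta|\le N/2$, then $D^\beta H$ is bounded and we use (3.13). Otherwise $|\gamma|\le N/2$, so $|D^\gamma v_s^\perp|\le Ct^{-1}$, while $|D^\beta H|\le CX_n$. This proves (3.15).

(B) *The terms of top order.* The commutation properties of $D$ give

$$
D^\alpha y=\mathcal MD^\alpha v+O(t^{-1}X_n),\qquad D^\alpha\eta=-t\bar\partial\Phi+O(t^{-1}X_n),
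$$

$$
D^\alpha H=-tA(\bar\partial\Phi)+\varepsilon D^\alpha\big(\tilde A(\hat\omega)\big)+O(t^{-1}X_n).
$$

By the chain rule,

$$
\big|D^\alpha\big(\tilde A(\hat\omega)\big)\big|+\big|D^\alpha\big(\tilde g(\hat\omega,\hat\omega)\big)\big|\le C_0\big(|D^\alpha v|+|D^\alpha U|\big)+CX_{n-1}.\tag{3.17}
$$

Also $|D^\alpha v|\le|\dot v_\alpha|+C_0|\psi_\alpha|$. By (3.5) and (3.2),

$$
-A(\bar\partial\Phi)v_s+t^{-1}\Phi_sy=-A(\bar\partial\Phi+\mu^{-1}\Phi_s\xi)v_s=-A(\partial\Phi)v_s .
$$

Hence (3.16) shows that $\mu\mathcal LD^\alpha v-A(\partial\Phi)v_s+t^{-1}Q_\alpha$ is admissible.

Since $\dot v_\alpha=D^\alpha v-\Phi\,\partial_rv$, we have

$$
\mu\mathcal L\dot v_\alpha=\mu\mathcal LD^\alpha v-A(\partial\Phi)v_s-\psi_\alpha\,\mu^2\mathcal L\partial_rv .
$$

Differentiating $\mathcal Lv=0$ gives

$$
\mathcal L\partial_rv=-(\partial_rA^i)\partial_iv+t^{-1}(\partial_rA^0)v+r^{-2}A^l\big(\nabla_lv-\mu^{-1}(\nabla_l\phi)v_s\big).
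$$

By (3.12), $\mu^2|\mathcal L\partial_rv|\le C_0\varepsilon/t$. Thus $\mu\mathcal L\dot v_\alpha+t^{-1}Q_\alpha$ is admissible.

(C) *The equation for $\Phi$.* Let $f_0$ and $f_\Omega$ be the partial derivatives of $f$ with respect to $D_0\phi$ and $\Omega\phi$. Applying $D^\alpha$ to (3.6) gives

$$
(2-t^{-1}f_0)D_0\Phi-t^{-1}\sum_\Omega f_\Omega\,\Omega\Phi=-\varepsilon D^\alpha\big(\tilde g(\hat\omega,\hat\omega)\big)+O(t^{-1}X_n).
$$

Division by $t(2-t^{-1}f_0)$ defines $L$. By (3.17), $L\Phi$ is admissible. ∎

In the next lemma, $\|\cdot\|$ is the norm of $L^2(\Sigma,ds\,d\omega)$.

**Lemma 3.5.** *There is an integer $\nu\ge1$, independent of $K$, such that*

$$
\sum_{|\alpha|\le N}\|D^\alpha z(t)\|\le C\rho(t)^{-\nu},\qquad t_\varepsilon\le t<T .
$$

*When $\varepsilon\ln t\le\tau_0/2$, the left side is at most $C$.*

*Proof.* Let $\varpi=e^sr^2/t^2$, and define

$$
E_n(t)=1+\sum_{1\le|\alpha|\le n}\int_\Sigma\mu\big(\varpi\,\dot v_\alpha\cdot A^0\dot v_\alpha+\psi_\alpha^2\big)\,ds\,d\omega .
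$$

Then $E_0=1$, $E_n(t_\varepsilon)\le C$, and

$$
\|W_n\|^2\le C_0E_n/\mu_*,\qquad \|\mu W_n\|^2\le C_0E_n .\tag{3.18}
$$

Let $1\le|\alpha|\le n\le N$.

(A) *The function $U$.* From $U_s=P\phi_s$ we get

$$
\partial_s(D^\alpha U-PD^\alpha\phi)=\mu D^\alpha P-P_sD^\alpha\phi+\sum c_{\beta\gamma}D^\beta P\,D^\gamma\phi_s ,
$$

where $|\beta|+|\gamma|=|\alpha|$ and $|\beta|,|\gamma|\ge1$ in the sum. The right side is bounded by $C(\mu W_n+W_{n-1})$. Integrating from $s=M$, we obtain

$$
\|D^\alpha U\|^2\le C\big(E_n+\|W_{n-1}\|^2\big),\qquad \|X_n\|\le C\|W_n\| .\tag{3.19}
$$

The second bound also holds for $n=0$.

(B) *The functions $\dot v_\alpha$.* Write a vector $\sigma\in\mathbb R^4$ as $(\sigma_0/\xi_0)\xi+(0,\tilde\sigma)$. Then $\sigma\cdot A(\xi)\sigma=\xi_0\,\tilde\sigma\cdot h\tilde\sigma$ and $|\sigma^\perp|\le|\tilde\sigma|+Ct^{-1}|\sigma|$. Therefore

$$
A(\xi)\le0,\qquad \sigma\cdot A(\xi)\sigma\le-\tfrac14|\sigma^\perp|^2+Ct^{-2}|\sigma|^2 .\tag{3.20}
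$$

For $\dot v=\dot v_\alpha$ we have the identity

$$
\partial_i\big(e^st^{-2}\,\dot v\cdot A^i\dot v\big)=e^st^{-2}\Big(2\dot v\cdot\mathcal L\dot v+\dot v\cdot(\partial_iA^i)\dot v+\mu^{-1}\dot v\cdot A(\xi)\dot v\Big).
$$

Integrate it over the shell, using $dx=\mu r^2ds\,d\omega$. At $s=M$ we have $\dot v=0$. At $s=-M-1$ the outward conormal is $-\xi$, so the outward flux is nonnegative by (3.20). Hence

$$
\frac d{dt}\int_\Sigma\mu\varpi\,\dot v\cdot A^0\dot v\le\int_\Sigma\varpi\Big(2\dot v\cdot\mu\mathcal L\dot v+\frac{C_0\varepsilon}t|\dot v|^2-\frac14|\dot v^\perp|^2\Big).\tag{3.21}
$$

After summation in $\alpha$, the last term absorbs the contribution of the $Q_\alpha$. Indeed, by (3.15),

$$
\frac2t\sum_\alpha|\dot v_\alpha\cdot Q_\alpha|\le\frac Ct\Big(G_nX_n+X_n(G_n+t^{-1}X_n)\Big)\le\frac14G_n^2+\frac C{t^2}X_n^2 .\tag{3.22}
$$

(C) *The functions $\psi_\alpha$.* By Lemma 3.3, $|L\mu|\le C_0\varepsilon/t$. Also $L(\mu\psi_\alpha^2)=2\psi_\alpha LD^\alpha\phi-\psi_\alpha^2L\mu$. An integration by parts on $\mathbb S^2$ gives

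$$
\frac d{dt}\int_\Sigma\mu\psi_\alpha^2\le\int_\Sigma\Big(2|\psi_\alpha||LD^\alpha\phi|+\frac{C_0\varepsilon}t\psi_\alpha^2\Big).\tag{3.23}
$$

Now sum (3.21) and (3.23) over $\alpha$, and use (3.14) and (3.22). In the inequality with index $\alpha$, the terms with coefficient $C_0$ involve only $\dot v_\alpha$ and $\psi_\alpha$ with that same index. Their sum is therefore at most $C_0\varepsilon t^{-1}\|W_n\|^2$, with no factor depending on $K$. Applying Young's inequality to the other terms, we get

$$
E_n'\le\frac\varepsilon t\Big(C_0\|W_n\|^2+C\sum_{|\alpha|\le n}\|D^\alpha U\|^2+C\|X_{n-1}\|^2\Big)+\frac C{t^2}\|X_n\|^2 .
$$

By (3.18), (3.19) and $Ct^{-1}\le\varepsilon$,

$$
E_n'\le\frac\varepsilon t\Big(\frac{C_0}{\mu_*}E_n+CE_n+\frac C{\mu_*}E_{n-1}\Big).
$$

Let $E=\sum_{n=0}^N\Lambda^{-n}E_n$, where $\Lambda$ exceeds the last constant $C$. Then

$$
E'\le\frac\varepsilon t\Big(\frac{C_0+1}{\mu_*}+C\Big)E .
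$$

Since $\rho'=-\varepsilon/t$ and $\rho\le\tau_0+1$, Lemma 3.3 gives $E\le C\rho^{-(C_0+1)/c_0}$. It gives $E\le C$ when $\varepsilon\ln t\le\tau_0/2$. The lemma now follows from (3.13), (3.18) and (3.19). ∎

Because $\nu$ does not depend on $K$, we can choose $K$ so as to improve (3.10).

**Proposition 3.6.** *Let $K=\nu+10$. For small $\varepsilon$, (3.10) implies (3.9) on $[t_\varepsilon,T]\times\Sigma$.*

*Proof.* We verify the hypothesis of Lemma 3.2. By Sobolev's inequality on $\Sigma$, the bounds of Lemma 3.5 hold pointwise for $|\alpha|\le N-2=K+\nu+4$. This suffices in the range $\varepsilon\ln t\le\tau_0/2$.

Suppose that $\varepsilon\ln T>\tau_0/2$, and put $\theta=\ln t$ and $\Theta=\ln T$. Then $\Theta-1>\ln t_\varepsilon$. Let $Y=D^\alpha z$ with $|\alpha|\le K+3$. We have

$$
|\partial_\theta^pY|\le C\varepsilon^{-\nu}(\Theta-\theta)^{-\nu},\qquad 0\le p\le\nu+1 .
$$

Thus $|Y|\le C\varepsilon^{-\nu}$ for $\theta\le\Theta-1$. For $\theta\ge\Theta-1$, Taylor's formula at $\Theta-1$ gives

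$$
|Y(\theta)|\le C\varepsilon^{-\nu}\Big(1+\int_{\Theta-1}^\theta\frac{(\theta-\theta')^\nu}{(\Theta-\theta')^\nu}\,d\theta'\Big)\le C\varepsilon^{-\nu}.
$$

Finally, $\varepsilon^{-\nu}\le t^\delta$ for $t\ge e^{\tau_0/(2\varepsilon)}$ and small $\varepsilon$. So Lemma 3.2 applies. ∎

## §4. The lower bound on the lifespan $T_\varepsilon$

We fix $K=\nu+10$. In this section we show that no singularity forms before $\mu$ vanishes. The first step is to control $u$ in the interior region

$$
I_t=\{x:\ r\le t+\phi(t,-M,\omega)\}.
$$

**Lemma 4.1.** *Under (3.10), $|u|\le C\varepsilon$ and $|\partial u|+|\partial^2u|\le C\varepsilon/t$ on $I_t$ for $t_\varepsilon\le t\le T$.*

*Proof.* The region $I_t$ meets the shell in the collar $-M-1\le s\le-M$, where $F_0=0$. By (3.4) and (3.10), $v$ and $\mu-1$ are $O(\varepsilon)$ in the collar, with $K-1$ derivatives. There the fields $Z$ are combinations of the fields $D$, with coefficients bounded together with $K-1$ derivatives. Hence, in the collar and for $|\alpha|\le4$,

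$$
|Z^\alpha s|\le C,\qquad |Z^\alpha u|\le\frac{C\varepsilon}t,\qquad |\bar\partial Z^\alpha u|\le\frac{C\varepsilon}{t^2},\qquad |u|_4\le\frac{C\varepsilon^2}t .\tag{4.1}
$$

Let $B(t)=\varepsilon^2+\||u|_4\|_{L^2(I_t)}$. At $t=t_\varepsilon$, the part of $I_t$ outside the collar lies in $\{q<-M\}$, where $w_0=0$ by Huygens' principle. So (2.4) with $j=1$ and (4.1) give $B(t_\varepsilon)\le C\varepsilon^2|\ln\varepsilon|$.

Assume that $B\le\varepsilon$ on an interval starting at $t_\varepsilon$. Choose a cutoff $\chi(s)$ equal to $1$ near $s=-M-1$ and to $0$ near $s=-M$. Extend it by $1$ on the inner side of the collar and by $0$ on the outer side.

Apply the first inequality of (2.1) to $\chi\partial Z^\alpha u$ for $|\alpha|\le2$, and the second to $\chi Z^\alpha u$ for $|\alpha|\le4$. With (4.1) and an integration in $r$ from $\partial I_t$, we obtain on $I_t$

$$
|u|_2\le\frac{CB}{t\langle q\rangle^{1/2}},\qquad [u]_2\le\frac{C\varepsilon}{t\langle q\rangle^{1/2}},\qquad \big\|[u]_4\big\|_{L^2(I_t)}\le C\varepsilon .\tag{4.2}
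$$

By (2.3), it follows that $\|g^{ij}\partial_{ij}Z^\alpha u\|_{L^2(I_t)}\le C\varepsilon B/t$ for $|\alpha|\le4$.

Put $\sigma_\alpha=\partial Z^\alpha u$ and

$$
\mathcal E=\varepsilon^4+\sum_{|\alpha|\le4}\int_{I_t}\sigma_\alpha\cdot A^0\sigma_\alpha\,dx .
$$

This quantity is comparable to $B^2$. We integrate $\partial_i(\sigma_\alpha\cdot A^i\sigma_\alpha)$ over $I_t$ and use (3.1). On $\partial I_t$, the vector $\sigma_\alpha-\bar\partial Z^\alpha u$ is a multiple of $\xi$, and $A(\xi)\xi=0$. By (4.1), the boundary flux therefore satisfies

$$
\Big|\int_{\mathbb S^2}\sigma_\alpha\cdot A(\xi)\sigma_\alpha\,r^2d\omega\Big|\le\frac{C\varepsilon^2}{t^2}.
$$

Consequently $\mathcal E'\le C\varepsilon t^{-1}\mathcal E+C\varepsilon^2t^{-2}$. Since $\varepsilon\ln T\le\tau_0+1$ and $t_\varepsilon\ge\varepsilon^{-2}$, Gronwall's inequality gives $B\le C\varepsilon^2|\ln\varepsilon|$. This improves the assumption $B\le\varepsilon$. Hence (4.2) holds on all of $[t_\varepsilon,T]$, and the lemma follows. ∎

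Let $T^*$ be the supremum of the times $T$ for which (3.10) holds. Then $T^*\le T_\varepsilon$. By Proposition 3.6, (3.9) holds on $[t_\varepsilon,T^*)\times\Sigma$. In particular, $z$ extends to $t=T^*$ as a $C^{K-1}$ function.

**Proposition 4.2.** *The function $\mu(T^*,\cdot)$ has a zero in $\Sigma$, and*

$$
|\varepsilon\ln T^*-\tau^*|\le C\varepsilon^J .\tag{4.3}
$$

*Proof.* At $t=T^*$ we have $\mu\ge0$, so $\bar\mu\ge-C\varepsilon^J$. By Lemma 2.4(ii),

$$
\varepsilon\ln T^*\le\tau^*+C\varepsilon^J<\tau_0+1 .
$$

Suppose that $\mu(T^*,\cdot)>0$ on $\Sigma$. By Lemma 2.2, (3.12) and Lemma 4.1, $(u,\partial u)$ is small and $\partial^2u$ is bounded on $[0,T^*)\times\mathbb R^3$. Hence $T_\varepsilon>T^*$.

The Hamilton–Jacobi equation (3.3) then has smooth coefficients beyond $T^*$. Its characteristics stay in a compact set up to $T^*$, so they continue smoothly past $T^*$. Up to that time, their projections to $\mathbb S^2$ form the flow of a $C^1$ vector field, because $\phi\in C^2$. This projection is therefore a diffeomorphism at $T^*$ and for a short time afterwards. Thus $\phi$ extends smoothly.

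Since $C'\varepsilon^J<\varepsilon/2$ in (3.9), the hypothesis (3.10) now holds for some $T>T^*$. This contradiction shows that $\mu(T^*,\cdot)$ has a zero. At that point $\bar\mu\le C\varepsilon^J$, and Lemma 2.4(ii) gives $\varepsilon\ln T^*\ge\tau^*-C\varepsilon^J$. ∎

In particular, we have proved the lower bound

$$
\varepsilon\ln T_\varepsilon\ge\tau^*-C\varepsilon^J .
$$

## §5. The upper bound on the lifespan $T_\varepsilon$ and proof of Theorem 1.1

It remains to show that the vanishing of $\mu$ is a singularity of $u$.

**Lemma 5.1.** *One has $T_\varepsilon=T^*$, and*

$$
\frac1{C\,t\ln(T_\varepsilon/t)}\le\|\partial^2u(t,\cdot)\|_{L^\infty}\le\frac C{t\ln(T_\varepsilon/t)},\qquad t_\varepsilon\le t<T_\varepsilon .\tag{5.1}
$$

*Proof.* Let $(s_*,\omega_*)$ be a zero of $\mu(T^*,\cdot)$. At this point and at $\tau=\varepsilon\ln T^*$, we have $\bar\mu=O(\varepsilon^J)$. By (2.6) and Lemma 2.4(i),

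$$
\tfrac12\kappa_2\partial_s\bar P=b=-\partial_\tau\bar\mu-a\bar\mu\ge c/2 .
$$

The function $\bar P$ does not depend on time. So (3.9) gives $|P_s(t,s_*,\omega_*)|\ge1/C$ for all $t\in[t_\varepsilon,T^*)$. The bound $|D_0\mu|\le C_0\varepsilon$ gives $\mu(t,s_*,\omega_*)\le C_0\varepsilon\ln(T^*/t)$. Along the curve $(s,\omega)=(s_*,\omega_*)$ we therefore have

$$
|\partial_r^2u|=\frac{\varepsilon|P_s|}{t\mu}\ge\frac1{C\,t\ln(T^*/t)} .
$$

Hence $u$ has no $C^2$ extension to $t=T^*$. This proves $T_\varepsilon=T^*$ and the lower bound in (5.1).

Letting $T\uparrow T^*$ in Lemma 3.3 gives $\mu\ge c_0\varepsilon\ln(T^*/t)$. The upper bound in (5.1) now follows from (3.12) in the shell. On $I_t$ it follows from Lemma 4.1, because $\varepsilon\ln(T^*/t)\le\tau_0+1$. ∎

*Proof of Theorem 1.1.* By Lemma 5.1 and (4.3), for every $J\ge2$,

$$
\varepsilon\ln T_\varepsilon=\mathcal T(F_0+\dots+\varepsilon^JF_J)+O(\varepsilon^J).
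$$

The Lipschitz property in Lemma 2.1 allows us to drop the term $\varepsilon^JF_J$. This proves (1.3) for $J\ge2$, and the case $J=1$ follows in the same way from the case $J=2$.

Taking $J=2$ and using the expansion in Lemma 2.1, we get $\ln T_\varepsilon=\tau_0/\varepsilon+\tau_1+o(1)$. This is (1.4).

The bounds on $u$ and $\partial u$ follow from Lemma 2.2 and (2.2) for $t\le t_\varepsilon$, and from (3.12) and Lemma 4.1 afterwards. Finally, $t\ln(T_\varepsilon/t)$ is comparable to $T_\varepsilon-t$ on $[T_\varepsilon/2,T_\varepsilon)$, so (5.1) gives (1.5). ∎

## References

[1] S. Alinhac, *Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels*, Comm. Partial Differential Equations 14 (1989), 173–230.

[2] S. Alinhac, *Blowup of small data solutions for a quasilinear wave equation in two space dimensions*, Ann. of Math. 149 (1999), 97–127.

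[3] S. Alinhac, *Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions, II*, Acta Math. 182 (1999), 1–23.

[4] S. Alinhac, *The null condition for quasilinear wave equations in two space dimensions*, I, Invent. Math. 145 (2001), 597–618; II, Amer. J. Math. 123 (2001), 1071–1101.

[5] S. Alinhac, *An example of blowup at infinity for a quasilinear wave equation*, Astérisque 284 (2003), 1–91.

[6] D. Christodoulou, *Global solutions of nonlinear hyperbolic equations for small initial data*, Comm. Pure Appl. Math. 39 (1986), 267–282.

[7] D. Christodoulou, *The formation of shocks in 3-dimensional fluids*, European Mathematical Society, 2007.

[8] D. Christodoulou and S. Miao, *Compressible flow and Euler's equations*, International Press, 2014.

[9] B. Ding, Y. Liu and H. Yin, *Global smooth solutions of 3-D quasilinear wave equations with small initial data*, arXiv:1407.7445.

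[10] B. Ding, I. Witt and H. Yin, *Blowup of classical solutions for a class of 3-D quasilinear wave equations with small initial data*, arXiv:1303.4225.

[11] B. Ding, I. Witt and H. Yin, *Blowup of smooth solutions for general 2-D quasilinear wave equations with small initial data*, arXiv:1307.1978.

[12] G. Holzegel, S. Klainerman, J. Speck and W. Wong, *Shock formation in small-data solutions to 3D quasilinear wave equations: an overview*, arXiv:1407.6276.

[13] L. Hörmander, *Lectures on nonlinear hyperbolic differential equations*, Springer, 1997.

[14] F. John, *Blow-up of radial solutions of $u_{tt}=c^2(u_t)\Delta u$ in three space dimensions*, Mat. Apl. Comput. 4 (1985), 3–18.

[15] F. John, *Existence for large times of strict solutions of nonlinear wave equations in three space dimensions for small initial data*, Comm. Pure Appl. Math. 40 (1987), 79–109.

[16] S. Klainerman, *The null condition and global existence to nonlinear wave equations*, Lectures in Appl. Math. 23, Amer. Math. Soc., 1986, 293–326.

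[17] S. Klainerman, Q. Wang, S. Yang and P. Yu, *Inevitable shock formation for 3-D compressible Euler flows*, arXiv:2608.09843.

[18] H. Lindblad, *On the lifespan of solutions of nonlinear wave equations with small initial data*, Comm. Pure Appl. Math. 43 (1990), 445–472.

[19] H. Lindblad, *Global solutions of quasilinear wave equations*, Amer. J. Math. 130 (2008), 115–157.

[20] S. Shkoller and V. Vicol, *The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions*, Invent. Math. 237 (2024).

[21] J. Speck, *Shock formation in small-data solutions to 3D quasilinear wave equations*, Math. Surveys Monogr. 214, Amer. Math. Soc., 2016; arXiv:1407.6320.
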